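# Logarithmic stability for Gel'fand's inverse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat kernel on a small ball, known up to an error δ, determines a closed Riemannian manifold up to Gromov–Hausdorff distance C|log δ|^(−α). This holds under bounds on sectional curvature and diameter alone, so collapse is allowed. It also holds under bounds on Ricci curvature, diameter and volume. An explicit example shows that a power of the logarithm is the correct modulus. Previously, a double-logarithmic estimate was known in a much smaller class, and only continuity was known in these two classes. The main tool is a unique continuation estimate for waves whose constants degenerate polynomially at the light cone.

## 1. Introduction

Fefferman, Ivanov, Kurylev, Lassas and Narayanan [FIKLN] showed how to construct a smooth manifold from approximate distances. A principal motivation [FIKLN, §1.2] is Gel'fand's inverse problem: recover a closed manifold from noisy samples of its heat kernel, or of its spectral data, on a small ball. Their construction loses only a power of the accuracy. The difficult step is the passage from local data to distances.

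### Previous results

Uniqueness follows from the Boundary Control method of Belishev and Kurylev [BK] and Tataru's unique continuation theorem [T]. Stability without a rate goes back to [AKKLT]. Without assumptions on the geodesic flow, the best results I know are the following.

- Bosi, Kurylev and Lassas [BKL] proved $d_{GH}\le C(\log|\log\delta|)^{-c}$. They assume bounds on the diameter, the injectivity radius, and the Ricci tensor with three derivatives. They leave open whether the double logarithm is optimal. Burago, Ivanov, Lassas and Lu [BILL] proved a double-logarithmic estimate for manifolds with boundary.
- Under bounds on sectional curvature and diameter, Kurylev, Lassas, Lu and Yamaguchi [KLLY] proved continuity without a rate. A quantitative result for the orbifolds arising from one-dimensional collapse is in [LLY].
- Under bounds on Ricci curvature, diameter and volume, Honda and Lu [HL] proved continuity without a rate.
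- Unique continuation for waves is logarithmically stable strictly inside the maximal double cone [LL]. In Euclidean space, Filippas and Oksanen [FO] bounded the constant exponentially near the boundary of the cone. They deduced a double-logarithmic estimate on the whole cone and asked whether it is optimal.

### New results

Fix $n\ge2$ and $\Lambda\ge1$. We consider two classes of closed connected smooth Riemannian $n$-manifolds:

$$\mathcal S:\quad |\sec|\le\Lambda,\quad \operatorname{diam}\le\Lambda;$$

$$\mathcal R:\quad |\mathrm{Ric}|\le\Lambda,\quad \operatorname{diam}\le\Lambda,\quad \operatorname{vol}\ge1/\Lambda .$$

Each manifold carries a measure $\mathfrak m$, which may be any constant multiple of its volume with total mass in $[1/\Lambda,\Lambda]$. The heat kernel $p(t,x,y)$ is taken with respect to $\mathfrak m$.

**Theorem A.** *There are $\alpha,C>0$, depending only on $n,\Lambda$, with the following property. Let $M_1,M_2$ both belong to $\mathcal S$ or both to $\mathcal R$, and let $0<\delta<1/2$. Let $z^i_j\in M_i$ be points ("sensors") indexed by a finite set $I\ni0$. Suppose that*

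1. *for $i=1,2$, every point of $B(z_0^i,1/\Lambda)$ is within $1/|\log\delta|$ of a sensor;*
2. *$|p_1(t,z^1_j,z^1_k)-p_2(t,z^2_j,z^2_k)|\le\delta$ for all $j,k\in I$ and $t\in[\frac12,1]$.*

*Then some correspondence between $M_1$ and $M_2$ contains all pairs $(z_j^1,z_j^2)$ and has distortion at most $C|\log\delta|^{-\alpha}$. In particular,*

$$d_{GH}(M_1,M_2)\le C|\log\delta|^{-\alpha}.$$

*For the class $\mathcal S$, the exponent $\alpha$ depends only on $n$.*

**Corollary 1.** *Hypothesis 2 can be replaced by the following: the first $|\log\delta|^n$ eigenvalues, and the values of corresponding orthonormal eigenfunctions at the sensors, agree within $\delta$.*

*Under either hypothesis, if $M_1,M_2\in\mathcal S$ have injectivity radius at least $1/\Lambda$ and $\delta$ is small, there is a diffeomorphism between them with bi-Lipschitz constant $1+C|\log\delta|^{-2\alpha/3}$.*

Thus accuracy $\varepsilon$ requires only polynomially many sensors, eigenpairs and digits in $1/\varepsilon$. The logarithm in Theorem A cannot be removed by any finite amount of regularity.

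**Theorem B.** *For all $n,k\ge2$ there are metrics $g_N^\pm$ on the $n$-torus, bounded in $C^k$ and converging uniformly to a flat metric as $N\to\infty$, and a fixed open set $U$ on which they coincide, such that*

$$\sup_{(0,1]\times U\times U}|p_N^+-p_N^-|\le Ce^{-cN},\qquad d_{GH}(g_N^+,g_N^-)\ge cN^{-k}.$$

The unique continuation theorem needs two definitions. A *normalized wave* is a smooth real solution of $u_{tt}=\Delta u$, defined for all $t\in\mathbb R$, with $|u|,|\nabla u|,|u_t|,|u_{tt}|\le1$. Its Gaussian averages in time are

$$u_s(t,x)=(4\pi s)^{-1/2}\int e^{-(t-t')^2/4s}\,u(t',x)\,dt'.$$

A radius $\rho\le1$ is *$L$-regular at $x$* if $B(x,20\rho)$ carries a smooth metric $g'$ with

$$|\sec_{g'}|\le(100\rho)^{-2},\qquad |g'-g|+\rho|\nabla g'|\le L^{-2}.$$

Smaller radii are then also $L$-regular.

**Theorem C.** *There are $C_0,L_0$, depending only on $n$, with the following property. Let $M$ be a complete $n$-manifold and $L\ge L_0$. Let $\varrho:M\to(0,1]$ be 1-Lipschitz, with $\varrho(y)$ $L$-regular at $y$ for every $y$. Let $\gamma$ be a curve of length $D$ from $z$ to $x$. For $T>0$ and $0<h\le1$ put*

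$$m=\int_\gamma\frac1\varrho+\log\frac{2+T}{h}.$$

*If a normalized wave satisfies $|u|\le e^{-L}$ on $[-T,T]\times B(z,h)$, then*

$$|u_s(t,x)|\le L\exp\Big(-\frac{(T-D-h-|t|)_+^2}{8s}\Big)\qquad\text{for all }t\in\mathbb R,\ s\ge e^{C_0m}/L.$$

The loss $e^{C_0m}$ is polynomial in $1/h$. For free waves, this removes the second logarithm on the whole cone.

**Corollary 2.** *Let $M$ be complete with $|\sec|\le\Lambda$, and let $B$ be a ball of radius at least $1/\Lambda$. If a normalized wave satisfies $|u|\le\delta<1/2$ on $[-T,T]\times B$, then*

$$|u(t,x)|\le C(n,\Lambda,T)\,|\log\delta|^{-\alpha(n)}\qquad\text{whenever }|t|+d(x,B)\le T.$$

I do not determine the best exponent in Theorem A; Theorem B shows that it is at most 2. Theorem B concerns heat kernel data only. Manifolds with boundary, and manifolds with only a lower Ricci bound, are not treated.

### Method

Gaussian averaging in time goes back to Robbiano [R] and Tataru [T]. Carleman inequalities with an error term in $\partial_t$, and foliations by hyperboloids, are also standard; see [FO]. We absorb the error term by Bernstein's inequality for polynomials. This gives a local estimate whose constants are uniform as the surface becomes characteristic (§2). A bounded number of applications then halves the distance to the light cone (§3).

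Sections 4 and 5 give a quantitative form of the Boundary Control method. The example in §6 uses a rapid angular oscillation, as in Mandache's example [M].

## 2. A local estimate

In §§2–3, constants depend only on $n$.

**Lemma 2.1.** *Let $f$ be holomorphic on the disc $|t-t_0|<2b$, where $t_0\in\mathbb R$, with $|f|\le e^{9N}$ and $N\ge1$. Then*

$$\int_{|t-t_0|\le b/4}|f'|^2dt\le C\frac{N^2}{b^2}\Big(\int_{|t-t_0|\le b/2}|f|^2dt+b\Big).$$

*Proof.* Rescale to $t_0=0$, $b=2$. By Cauchy's estimates, the Taylor polynomial $P$ of degree $d=\lceil 20N\rceil$ satisfies $|f-P|+|f'-P'|\le C$ on $[-1,1]$. Expansion in Legendre polynomials gives $\int_{-1}^1(1-t^2)|P'|^2\le d(d+1)\int_{-1}^1|P|^2$. ∎

Let $\Omega$ be an open subset of the ball of radius 10 in $\mathbb R^n$, with a smooth metric $g$ whose eigenvalues lie in $[\frac12,2]$. For $0\le\nu<1$ and $0<\ell\le1$, put

$$q=1-\nu^2,\qquad b=\varepsilon q\ell,$$

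where $\varepsilon=\varepsilon(n)$ is a small constant fixed below. Let $r$ be a smooth function on $\Omega$ such that $\{|r|\le4\ell\}$ is compact and, on that set,

$$\ell|\nabla^2r|\le1,\qquad \big||\nabla r|^2-1\big|+\ell\big|\nabla|\nabla r|^2\big|\le b. \tag{2.1}$$

**Lemma 2.2.** *Let $L\ge1/b$ and $1\le N\le L^2$. Let $v$ be a normalized wave on $\mathbb R\times\Omega$, entire in $t$, with $|v|\le e^{8N}$ for $|\operatorname{Im}t|\le2b$. Suppose that*

$$|v|\le Le^{-N}\quad\text{on }\{|t|\le2\ell,\ |r|\le4\ell,\ r+\nu t\le-b\}.$$

*Then $|v|\le L^Ce^{-cN}$ on $\{|t|\le b/8,\ |r|\le b/8\}$. The constants do not depend on $\nu$.*

*Proof.* Put

$$\varphi=-r-\nu t+3b-\frac{8bt^2}{\ell^2},\qquad \tau=\frac N{64b^2},\qquad S=\frac\tau2(\varphi^2-4b^2),$$

$$E=\{|t|\le2\ell,\ 0\le\varphi\le7b\},\qquad E_0=\{|t|\le\ell/2,\ 2b\le\varphi\le5b\}.$$

On $E$ we have $|r|\le3\ell$ and $2S\le N$. Let $\chi$ be a product of fixed cutoffs in $t/\ell$ and $\varphi/b$, equal to 1 near $E_0$ and supported in $\{|t|\le\ell,\ b\le\varphi\le6b\}$. Set $W=e^S\chi v$.

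*Step 1: the cutoff region.* At each point of $E\setminus E_0$, either $S\le0$ or $r+\nu t\le-b$. Hence

$$e^{2S}|v|\le L\quad\text{on }E\setminus E_0. \tag{2.2}$$

Choose a cutoff $\tilde\chi\ge0$ equal to 1 on $\operatorname{supp}d\chi$, supported in $E\setminus E_0$, with gradient $O(1/b)$. Multiply $v_{tt}+\Delta v=2v_{tt}$ by $\tilde\chi e^{2S}v$ and integrate by parts. The normalization of $v$ and (2.2) give

$$\int_{\operatorname{supp}d\chi}e^{2S}\big(v^2+v_t^2+|\nabla_x v|^2\big)\le L^C. \tag{2.3}$$

*Step 2: the time derivative.* Let $(t_0,x)\in\operatorname{supp}\chi$. On the complex disc $|t-t_0|<2b$ we have $|\varphi_t|\le2$ and $|\varphi|\le10b$, so $|e^Sv|\le e^{9N}$. The real interval $|t-t_0|\le b/2$ lies in $E$. Apply Lemma 2.1 to $e^Sv$, sum over a maximal $b/4$-separated set of such $t_0$, and integrate in $x$. With (2.2), this gives

$$\|W_t\|_2^2\le C\tau^2b^2\|W\|_2^2+L^C. \tag{2.4}$$

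The first constant $C$ is independent of $\varepsilon$.

*Step 3: the Carleman inequality.* In this step, $\nabla$ and $\langle\cdot,\cdot\rangle$ refer to the metric $g-dt^2$, and $\Box=\Delta-\partial_t^2$. Split a vector $\xi$ into its time component $\xi_t$, its component $\xi_n$ along $\nabla r/|\nabla r|$, and the remaining spatial part $\xi^\perp$. Write $\nabla^\perp W=(\nabla W)^\perp$. On $\operatorname{supp}\chi$, (2.1) and $b/\ell=\varepsilon q$ give

$$\langle\nabla\varphi,\nabla\varphi\rangle=q(1+O(\varepsilon)),\qquad |\varphi\nabla^2\varphi(\xi,\xi)|\le C\varepsilon\big(q|\xi^\perp|^2+q^2\xi_n^2+q^2\xi_t^2\big). \tag{2.5}$$

Let $V=\nabla S$ and $Q=\langle V,V\rangle$. Since $\nabla^2S=\tau(d\varphi^2+\varphi\nabla^2\varphi)$ and $V^\perp=0$,

$$Q=\tau^2\varphi^2q(1+O(\varepsilon)),\qquad \Box S=\tau q(1+O(\varepsilon)),\qquad VQ=2\tau^3\varphi^2q^2(1+O(\varepsilon)).$$

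Let $\mu>0$ be small, and put $\kappa=(1+\mu)\tau q$ and $k=\kappa-\Box S$. For $\varepsilon\ll\mu$ we have $\frac12\mu\tau q\le k\le2\mu\tau q$. Now

$$F:=e^S\Box(\chi v)=\Box W+QW-2VW-(\Box S)W.$$

Since $\kappa$ is constant, integration by parts gives

$$\begin{aligned}-\int F\,(2VW+\kappa W)=\int\Big[&2\nabla^2S(\nabla W,\nabla W)+k\langle\nabla W,\nabla W\rangle+(VQ-kQ)W^2\\&+(2VW+(\Box S)W)(2VW+\kappa W)\Big].\end{aligned} \tag{2.6}$$

The left side is at most $L^C$ by (2.3). The last product is at least $-k^2W^2/4$. Since $\tau b^2\ge1/64$, for small $\mu$ we have

$$VQ-kQ-k^2/4\ge\tau^3b^2q^2.$$

For the gradient terms, put $Y=\langle\nabla\varphi,\nabla W\rangle=-|\nabla r|W_n-\varphi_tW_t$. Solving for $W_n$ gives

$$W_n^2\le C(Y^2+W_t^2),\qquad W_n^2-W_t^2\ge-C\big(|YW_t|+qW_t^2\big).$$

Together with (2.5), this yields

$$2\nabla^2S(\nabla W,\nabla W)\ge2\tau Y^2-C\varepsilon\tau\big(q|\nabla^\perp W|^2+Y^2+q^2W_t^2\big),$$

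$$k\langle\nabla W,\nabla W\rangle\ge\tfrac12\mu\tau q|\nabla^\perp W|^2-C\mu\tau\big(Y^2+q^2W_t^2\big).$$

For $\varepsilon\ll\mu\ll1$, the sum is at least $-C\mu\tau q^2W_t^2$. Thus (2.6) implies

$$\tau^3b^2q^2\|W\|_2^2\le C\mu\tau q^2\|W_t\|_2^2+L^C.$$

The same power of $q$ appears on both sides. So we may fix $\mu$, and then $\varepsilon$, depending only on $n$, such that (2.4) lets us absorb the first term on the right. We obtain $\|W\|_2\le L^C$.

*Step 4: conclusion.* On $\{|t|,|r|\le b/4\}$ we have $2.4b\le\varphi\le3.5b$, so $\chi=1$ and $S\ge cN$. The $L^2$ norm of $v$ there is therefore at most $L^Ce^{-cN}$. If $|v|=a$ at a point of $\{|t|,|r|\le b/8\}$, the Lipschitz bound gives $|v|\ge a/2$ on a ball of radius $cab$ inside the larger set. Hence $a^{n+3}\le L^Ce^{-cN}$. ∎

## 3. Proof of Theorem C

### Arrival times

Each $u_s$ is a normalized wave, is entire in $t$, and satisfies $|u_s|\le e^{(\operatorname{Im}t)^2/4s}$. For any function $f$ of time,

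$$|f|\le e^{-(T-|t|)_+^2/4\sigma}\quad\Longrightarrow\quad|f_s|\le2e^{-(T-|t|)_+^2/4(\sigma+s)}. \tag{3.1}$$

Indeed, $e^{-a_+^2/4\sigma}=\inf_{k\ge0}e^{\sigma k^2-ka}$, and Gaussian averaging multiplies $e^{\pm kt}$ by $e^{sk^2}$.

For $s\ge1/L$, let $\mathcal T_s(x)$ be the supremum of those $T$ for which

$$|u_{s'}(t,x)|\le Le^{-(T-|t|)_+^2/8s'}\qquad\text{for all }t\in\mathbb R,\ s'\ge s.$$

It is nondecreasing in $s$. Further averaging repairs any loss of constants, as follows.

**Lemma 3.1.** *If $A\ge1$ and $|u_s(t,x)|\le L^Ae^{-(T-|t|)_+^2/As}$ for all $t$, then $\mathcal T_{A^2s}(x)\ge T$.*

*Proof.* Since $|u_s|\le1$, we may raise the bound to the power $1/(2A)$. Apply (3.1) with $\sigma=A^2s/2$ to $u_{s'}=(u_s)_{s'-s}$, and use $2\sqrt L\le L$. ∎

Let $\rho\ge L^{-1/2}$ be $L$-regular at $x_0$. Let $\pi$ be the exponential map of $g'$ at $x_0$, restricted to the ball of radius $10\rho$, and put $r(\xi)=|\xi|$. The map $\pi$ is a local diffeomorphism, but need not be injective. Pull back $g$, $u$ and $\mathcal T_s$ by $\pi$.

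By Rauch and Hessian comparison for $g'$, the eigenvalues of $g$ lie in $[\frac12,2]$, and for $r\ge\rho/4$,

$$\rho|\nabla^2r|\le10,\qquad \big||\nabla r|^2-1\big|+\rho\big|\nabla|\nabla r|^2\big|\le CL^{-2}.$$

Thus $r-r_1$ satisfies (2.1) whenever $\rho/2\le r_1\le5\rho$, $\ell\le\rho/100$ and $b\ge1/L$. Moreover $d(x_0,\pi\xi)\le r(\xi)+CL^{-2}$, and every $x\in B(x_0,2\rho)$ has a preimage with $r\le d(x_0,x)+CL^{-2}$.

**Lemma 3.2.** *There are $K,c>0$ such that the following hold for $s\ge1/L$, $T\le\sqrt L$ and $\rho/2\le r_1\le5\rho$.*

*(a) If $\mathcal T_s\ge T$ on $\{r\le r_1\}$, then $\mathcal T_{Ks}\ge T-\rho$ on $\{r\le r_1+c\rho\}$.*

*(b) Let $\eta>0$, $0<\ell\le\rho/100$ and $T\ge2\ell$. If $\mathcal T_s\ge T-(1+\eta)(r-r_1)$ on $\{|r-r_1|\le4\ell\}$, then $\mathcal T_{Ks}\ge T+c\ell\eta/(1+\eta)$ on $\{r=r_1\}$.*

*Proof.* We apply Lemma 2.2 to time translates of $u_s$. Its conclusion is trivial for $N<1$.

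(a) Take $\nu=0$ and $\ell=\rho/100$. For any $t_0$ with $a=T-|t_0|\ge4\ell$, the hypotheses hold at time $t_0$ with $N=a^2/32s$. So $|u_s(t_0,\cdot)|\le L^Ce^{-ca^2/s}$ for $|r-r_1|\le b/8$. Now apply Lemma 3.1.

(b) Take $\nu=1/(1+\eta)$ and $N=b^2/8s$, and center at time $T$. If $N\ge1$, then $b\ge1/L$. Where $r-r_1+\nu(t-T)\le-b$ and $|t-T|\le2\ell$, the assumed arrival time exceeds $|t|=t$ by at least $b$. So Lemma 2.2 applies. Using time reversal as well, we get on $\{r=r_1\}$

$$|u_s|\le L^Ce^{-cb^2/s}\qquad\text{for }\big||t|-T\big|\le b/8.$$

For $|t|\le T-b/8$, use the hypothesis and $T-|t|\ge\frac12(T+b/8-|t|)$. Lemma 3.1 now gives $\mathcal T_{Ks}\ge T+b/8$. Finally, $b\ge\varepsilon\ell\eta/(1+\eta)$. ∎

### From one ball to the next

For a constant $\vartheta\in(0,1)$ chosen below, let $H(x_0,\rho,T,s)$ denote the statement

$$\mathcal T_{K^js}\ge T-d(x_0,\cdot)-\vartheta^j\rho\quad\text{on }B(x_0,\rho),\text{ for all integers }j\ge0.$$

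**Lemma 3.3.** *There are $\vartheta\in(0,1)$ and $J,C_1\ge1$ with the following property. Let $\rho\ge L^{-1/2}$ be $L$-regular at $x_0$, let $s\ge1/L$, and let $C_1\rho\le T\le\sqrt L$. If $d(x_0,x_1)\le\rho/2$ and $\rho/2\le\rho_1\le3\rho/2$, then*

$$H(x_0,\rho,T,s)\ \Longrightarrow\ H\big(x_1,\rho_1,\,T-d(x_0,x_1)-1/L,\,K^Js\big).$$

*Proof.* With $T'=T-CL^{-2}$, the hypothesis gives

$$\mathcal T_{K^js}\ge T'-r-\vartheta^j\rho\quad\text{on }\{r\le\rho/2\}. \tag{3.2}$$

Start from $j=0$ and apply Lemma 3.2(a) a bounded number $J_1$ of times. We obtain a constant $A\ge1$, independent of $\vartheta$, such that

$$\mathcal T_{K^{J_1}s}\ge T'-A\rho\quad\text{on }\{r\le5\rho\}. \tag{3.3}$$

For $0\le r\le5\rho$ define

$$y=r-3\rho,\qquad e_j=9\vartheta^j\rho^2,\qquad R_j=\sqrt{y^2+e_j},\qquad U_j=A(R_j+y)=\frac{Ae_j}{R_j-y}.$$

These functions satisfy

$$U_j\ge A\vartheta^j\rho,\qquad U_{j+1}\ge\vartheta U_j,\qquad U_j'=\frac{U_j}{R_j}\in(0,2A),\qquad U_j''=\frac{Ae_j}{R_j^3},\qquad Ae_j\le2U_jR_j.$$

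We claim that for every $j\ge0$,

$$\mathcal T_{K^{J_1+j}s}\ge T'-r-U_j(r)\quad\text{on }\{r\le5\rho\}. \tag{3.4}$$

By (3.2) and (3.3), this holds if $j=0$, if $r\le\rho/2$, or if $r\ge4\rho$.

Assume (3.4) for some $j$, and fix $r_1\in[\rho/2,4\rho]$. Put $R=R_j(r_1)\le4\rho$ and $U=U_j(r_1)\le5A\rho$. Let $\eta=U/R$ and $\ell=\varepsilon_1R$, where $\varepsilon_1\le1/400$. For $|r-r_1|\le4\ell$ we have $R_j\ge R/2$, so $U_j''\le16U/R^2$. By Taylor's formula, the right side of (3.4) is there at least

$$T_1-(1+\eta)(r-r_1),\qquad\text{where }T_1=T'-r_1-(1+128\varepsilon_1^2)U.$$

With $C_1=20A$ we have $T_1\ge2\ell$. Lemma 3.2(b) improves $T_1$ by at least $2c_1\varepsilon_1U$, where $2c_1=c/(1+2A)$. Fix $\varepsilon_1\le c_1/128$ and put $\vartheta=1-c_1\varepsilon_1$. The new bound at $r_1$ is at least

$$T'-r_1-\vartheta U\ge T'-r_1-U_{j+1}(r_1).$$

This proves (3.4).

For $r\le5\rho/2$ we have $U_j\le9A\vartheta^j\rho$. Hence

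$$\mathcal T_{K^{J_1+j}s}\ge T-1/L-d(x_0,\cdot)-9A\vartheta^j\rho\quad\text{on }B(x_0,2\rho).$$

Choose $J$ with $9A\vartheta^{J-J_1}\le1/2$ and use the triangle inequality. ∎

### Proof of Theorem C

We may assume $T>D+h$. We may also assume $e^{C_0m/2}\le L$, since otherwise $s\ge T^2$ and the conclusion is trivial. Taking $C_0\ge16$, we have $T,1/h\le e^m\le L^{1/8}$.

Put $s_0=(1+T^2)/L$. By (3.1) with $\sigma=T^2/4L$, we have $\mathcal T_{s_0}\ge T$ on $B(z,h)$. This settles the case $D<h$.

Otherwise, since $\varrho$ is 1-Lipschitz, $m\ge\log(1+D/(2\min_\gamma\varrho))$. Thus $\min_\gamma\varrho\ge\frac12L^{-1/4}$. Parametrize $\gamma$ by arclength and put

$$\rho(a)=(2C_1)^{-1}\min\{\varrho(\gamma(a)),\ h+a,\ h+D-a\}\ge L^{-1/2}.$$

Define $a_0=0$ and $a_{i+1}=\min\{D,\,a_i+\rho(a_i)/2\}$. This sequence reaches $D$ after $k\le1+C\int_0^D\rho^{-1}\le Cm$ steps, and $k/L\le h/2$. The numbers $T_i=T-a_i-i/L$ therefore satisfy $T_i\ge C_1\rho(a_i)$.

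By Lemma 3.3 and induction, $H(\gamma(a_i),\rho(a_i),T_i,K^{iJ}s_0)$ holds for all $i\le k$. Choose $j\le Cm$ with $\vartheta^j\le h/2$. Then

$$\mathcal T_{K^{j+kJ}s_0}(x)\ge T-D-h,$$

and $K^{j+kJ}s_0\le e^{C_0m}/L$ if $C_0$ is large enough. ∎

*Proof of Corollary 2.* We may assume that $L=|\log\delta|$ is large. Take $\varrho=1/(100\Lambda)$, $h=L^{-1/(2C_0+3)}$ and $s=h^3$. Suppose $|t|+d(x,B)\le T-3h$. Choose $z$ with $B(z,h)\subset B$ and $d(x,z)\le d(x,B)+h$. Along a minimizing geodesic, $m\le2\log(1/h)$, so Theorem C gives $|u_s(t,x)|\le Le^{-1/8h}$. Since $u$ is Lipschitz, $|u-u_s|\le C\sqrt s$, and the bound $|u|\le Ch$ extends to the whole cone. ∎

## 4. Geometric lemmas

From now on, $M$ belongs to $\mathcal S$ or $\mathcal R$, and constants depend on $n,\Lambda$. Write $P_t=e^{t\Delta}$.

### Heat kernel estimates

We use standard consequences of the lower Ricci bound. The Li–Yau inequality [LY] states that a positive solution of the heat equation satisfies, for $1<a\le2$ and $0<t_1<t_2$,

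$$v(t_1,x)\le v(t_2,y)\Big(\frac{t_2}{t_1}\Big)^n\exp\Big(\frac{a\,d(x,y)^2}{4(t_2-t_1)}+\frac{C(t_2-t_1)}{a-1}\Big).$$

For $0<t\le\frac12$ we have

$$t^Ce^{-d(x,y)^2/4t}\le p(t,x,y)\le t^{-C}e^{-d(x,y)^2/4t},\qquad \|P_tf\|_{C^1}\le t^{-C}\|f\|_2. \tag{4.1}$$

For the lower bound, take $t_1=t^2$, $t_2=t$ and $a=1+t$, and use $p(t_1,x,x)\ge1/\mathfrak m(M)$. For the upper bound, the same inequality bounds $p(t,x,y)$ by a constant times the average of $p(t+2t^2,\cdot,\cdot)$ over $B(x,t)\times B(y,t)$. Then apply the Davies–Gaffney inequality

$$\langle P_t1_E,1_F\rangle\le\sqrt{\mathfrak m(E)\mathfrak m(F)}\,e^{-d(E,F)^2/4t}$$

and $\mathfrak m(B(x,t))\ge ct^n$. The gradient bound follows from $|\nabla P_tf|^2\le e^{Ct}P_t|\nabla f|^2$.

The local Harnack inequality gives uniform Hölder continuity. So there is $\theta\in(0,1)$ such that, for $\rho\le1$, solutions of the heat equation satisfy

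$$|v(t,y)-v(t,y')|\le\tfrac12\sup_{[t-\rho^2,t]\times B(y,\rho)}|v|\qquad\text{if }d(y,y')\le\theta\rho. \tag{4.2}$$

**Lemma 4.1.** *Let $v$ solve the heat equation on $Q=[t-k\rho^2,t]\times\bar B(y,k\rho)$, where $k\in\mathbb N$ and $\rho\le1$. Suppose every point of $\bar B(y,k\rho)$ is within $\theta\rho$ of a point of $X$. Then*

$$|v(t,y)|\le2\sup_{Q\cap(\mathbb R\times X)}|v|+2^{-k}\sup_Q|v|.$$

*Proof.* Let $a_i$ be the supremum of $|v|$ on $[t-i\rho^2,t]\times\bar B(y,i\rho)$. By (4.2), $a_i\le\sup_{Q\cap(\mathbb R\times X)}|v|+a_{i+1}/2$ for $i<k$. Iterate. ∎

### Distance functions separate points

Write $d_x=d(x,\cdot)$.

**Lemma 4.2.** *For $x\ne y$ and $h>0$,*

$$\mathfrak m\{|d_x-d_y|\le h\}\le Ch\,d(x,y)^{-2n-3}.$$

*Proof.* We may assume $\rho=d(x,y)\ge4h$. Put $a=(d_x+d_y)/2\ge\rho/2$ and $b=d_x-d_y$. Almost everywhere,

$$\langle\nabla a,\nabla b\rangle=0,\qquad|\nabla a|^2=1-\tfrac14|\nabla b|^2.$$

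Let $f=d_x^2-d_y^2=2ab$, so that $|\nabla f|\ge\rho|\nabla b|$. By Laplacian comparison, $\Delta d_x^2\le C\mathfrak m$. This measure has total mass zero, so its total variation is at most $C$. The same therefore holds for $\Delta f$. Testing $\Delta f$ against the truncation of $f$ at $\pm4\Lambda h$ gives

$$\int_{\{|b|\le2h\}}|\nabla b|^2\le Ch\rho^{-2}. \tag{4.3}$$

Let $\phi=\min\{1,(2-|b|/h)_+\}$. On its support, $d_x,d_y\ge a/2$. Hence $\Delta a\le(2n-2)/a+C'$ there, in the sense of distributions. Test this inequality against $\phi G$, where $G=a^{-2n}e^{-C'a}$. Since $\langle\nabla\phi,\nabla a\rangle=0$,

$$\int\phi G\Big(\frac{2n}a+C'\Big)\Big(1-\frac{|\nabla b|^2}4\Big)\le\int\phi G\Big(\frac{2n-2}a+C'\Big).$$

By (4.3), $\int\phi G/a\le Ch\rho^{-2n-3}$. Finally, $G/a\ge c$. ∎

### Regular scales

Let $h=L^{-\beta}$, where $\beta>0$ will be fixed in §5 and $L$ is large in terms of $n,\Lambda,\beta$. We define a function $\varrho$ as in Theorem C and an $h^2$-dense set $X\subset M$.

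For $M\in\mathcal S$, take $\varrho=1/(100\Lambda)$ and $X=M$.

For $M\in\mathcal R$, let $r_H(x)\le1$ be the harmonic radius. It is the largest radius $r$ of a harmonic chart centered at $x$ in which $\|g_{ij}-\delta_{ij}\|_\infty+r\|\partial g_{ij}\|_\infty\le10^{-3}$. Replacing $r_H$ by the smaller, comparable function $\inf_y(r_H(y)+d_y)$, we may assume that it is 1-Lipschitz.

Cheeger and Naber [CN, Theorem 1.8 and the remark following it] proved an estimate which, after rescaling, gives

$$\operatorname{vol}\{y\in B(x,R):r_H(y)\le\kappa R\}\le C\kappa^2R^n\qquad(0<\kappa,R\le1). \tag{4.4}$$

Balls of radius $R\le1$ have volume comparable to $R^n$. So for a small constant $c_2$, the set $X=\{r_H\ge c_2h^2\}$ is $h^2$-dense. Put

$$\varrho=c_3\min\{r_H,(\log L)^{-1/2}\}.$$

**Lemma 4.3.** *Let $M\in\mathcal R$. For a suitable $c_3>0$, the radius $\varrho(x)$ is $L$-regular at every $x$. If $x\in X$ and $\gamma_{xz}$ denotes a minimizing geodesic from $x$ to $z$, then*

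$$\int_M\Big(\int_{\gamma_{xz}}\frac1\varrho\Big)d\operatorname{vol}(z)\le C_2\log\frac1h, \tag{4.5}$$

*where $C_2$ is independent of $\beta$.*

*Proof.* Rescale the radius $\min\{r_H(x),(\log L)^{-1/2}\}$ to 1. In the harmonic chart,

$$g^{ab}\partial_a\partial_bg=-2\,\mathrm{Ric}+\mathcal Q(g,\partial g),\qquad|\mathrm{Ric}|\le\Lambda/\log L,$$

where $\mathcal Q$ is quadratic in $\partial g$. Interior estimates bound $g$ in $W^{2,2n}\subset C^{1,1/2}$.

Fix $x_0$ in the half ball and put $\mathcal L=g^{ab}(x_0)\partial_a\partial_b$. Choose a quadratic polynomial $P$ with bounded coefficients and $\mathcal LP=\mathcal Q(x_0)$. By Hölder's inequality, the mean of $|\mathcal L(g-P)|$ over a small ball $B(x_0,t)$ is at most $C(1/\log L+t^{1/2})$.

Let $\eta_\ell$ be a standard mollifier and $\Gamma$ the fundamental solution of $\mathcal L$. Since $\eta_\ell-\eta_{2\ell}$ has mean zero,

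$$|\partial^2\Gamma*(\eta_\ell-\eta_{2\ell})(\xi)|\le C\ell(\ell+|\xi|)^{-n-1}.$$

Near $x_0$, write $g-P$ as the potential of a cutoff of $\mathcal L(g-P)$ plus a bounded $\mathcal L$-harmonic function. We obtain

$$|\partial^2g*(\eta_\ell-\eta_{2\ell})(x_0)|\le C(1/\log L+\ell^{1/2}).$$

Sum over the $O(\log L)$ dyadic scales above $L^{-5}$. This shows that $g'=g*\eta_{L^{-5}}$ is bounded in $C^2$. Also $\|g'-g\|_{C^1}\le CL^{-5/2}$. The first assertion follows.

For (4.5), use polar coordinates at $x$. Before the cut locus, the volume density satisfies $\mathcal J(t')\le C(t'/t)^{n-1}\mathcal J(t)$ for $t\le t'$. Fubini's theorem gives

$$\int_M\int_{\gamma_{xz}}r_H^{-1}\le C\int_Mr_H^{-1}d_x^{1-n}.$$

By (4.4), each dyadic annulus about $x$ contributes at most $C$. So does $B(x,c_2h^2/2)$, because $x\in X$. There are $O(\log(1/h))$ remaining annuli. Finally, $\varrho^{-1}\le C(r_H^{-1}+\sqrt{\log L})$, and $\sqrt{\log L}\le\log(1/h)$ for large $L$. ∎

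## 5. Proof of Theorem A

We may assume that $\delta$ is small. Set

$$L=|\log\delta|^{1/5},\qquad\sigma=L^{-2},\qquad h=L^{-\beta},\qquad s=h^3,$$

where $\beta\le1/10$ is fixed below. The sensors have mesh $L^{-5}$.

A quantity is *negligible* if it is $O(e^{-c/h})$, and $\approx$ denotes equality up to a negligible error. Multiplication by a power of $L$ preserves negligibility.

### The data determine inner products of waves

Write $\mathcal C_t=\cos(t\sqrt{-\Delta})$. A *control* is a signed measure $a$ on $I\times[-2\Lambda,2\Lambda]\times[\sigma,2\sigma]$ of total variation at most $2e^{2L}$. It produces a function on each manifold:

$$W_ia=\int\mathcal C_t\,p_i(\tau,z_j^i,\cdot)\,da(j,t,\tau)\in L^2(M_i).$$

**Lemma 5.1.** *For controls $a,a'$ and $0\le\tau\le\frac12$,*

$$|\langle P_\tau W_1a,W_1a'\rangle-\langle P_\tau W_2a,W_2a'\rangle|\le e^{-cL^3}. \tag{5.1}$$

*Moreover, for all $j,k\in I$,*

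$$|d_1(z^1_j,z^1_k)-d_2(z^2_j,z^2_k)|\le h. \tag{5.2}$$

*Proof.* Put $F(\zeta)=p_1(\zeta,z_j^1,z_k^1)-p_2(\zeta,z_j^2,z_k^2)$. By the eigenfunction expansion and (4.1), $F$ is holomorphic and bounded by $L^C$ on $\operatorname{Re}\zeta>\sigma/2$. On $[\frac12,1]$ it is at most $e^{-L^5}$.

By Hopf's lemma, the harmonic measure of this slit in the half-plane is at least $c\sigma$ at points with $\operatorname{Re}\zeta\ge\sigma$ and $|\zeta|\le2$. The two-constants theorem gives $|F|\le e^{-cL^3}$ at those points.

The kernels of $\mathcal C_tP_\zeta$ at the two pairs of sensors differ by $\sum_lt^{2l}F^{(l)}(\zeta)/(2l)!$. For $2\sigma\le\zeta\le1$ and $|t|\le4\Lambda$, Cauchy's estimates bound this by

$$e^{-cL^3}\sum_l\frac{l!}{(2l)!}\Big(\frac{t^2}\sigma\Big)^l\le e^{-cL^3+16\Lambda^2L^2}.$$

Since $2\mathcal C_t\mathcal C_{t'}=\mathcal C_{t+t'}+\mathcal C_{t-t'}$, integration against $a\otimes a'$ proves (5.1).

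At time $2\sigma$, both heat kernels are at least $e^{-CL^2}$. Their ratio at corresponding sensors therefore lies in $[\frac12,2]$. By (4.1), the squared distances differ by at most $CL^{-2}\log L\le h^2$. This proves (5.2). ∎

### Good sensors

Let $X_i\subset M_i$ and $\varrho$ be as in §4. Call $j\in I$ *good for* $x\in X_i$ if $z_j^i\in B(z_0^i,1/2\Lambda)$ and some minimizing geodesic $\gamma$ from $x$ to a point of $B(z_j^i,h)$ satisfies

$$\int_\gamma\varrho^{-1}\le A_0\log(1/h).$$

**Lemma 5.2.** *The constant $A_0$ can be chosen independently of $\beta$, with $A_0=1$ for $\mathcal S$, so that the following holds. Given three points of $X_1\sqcup X_2$, let $I'$ be the set of indices good for all three. Then*

$$\mathfrak m_i\Big(\bigcup_{j\in I'}B(z_j^i,h)\Big)\ge c\qquad(i=1,2).$$

*Proof.* Fix $i$. Let $I_0$ index a maximal $3h$-separated set of sensors in $B(z_0^i,1/4\Lambda)$. The corresponding $4h$-balls cover $B(z_0^i,1/5\Lambda)$. By (5.2), in both manifolds the $h$-balls are disjoint and their centers lie within $1/2\Lambda$ of the central sensor.

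For $\mathcal S$, every index in $I_0$ is good when $L$ is large. Volume doubling finishes the proof.

For $\mathcal R$, we have $|I_0|\ge ch^{-n}$. If $j\in I_0$ is not good for a given point, the inner integral in (4.5) exceeds $A_0\log(1/h)$ on the entire corresponding $h$-ball. There are therefore at most $Ch^{-n}/A_0$ such indices. For large $A_0$, at least half of $I_0$ is good for all three points. ∎

Now fix $\beta$ by $1/\beta=C_0(A_0+2)+10$.

**Lemma 5.3.** *Let $j$ be good for $x\in X_i$, and let $\tau\in[s,2s]$. There is a control $a$, of total variation at most $e^{2L}$, such that*

$$\|W_ia-p_i(\tau,x,\cdot)\|_2\approx0. \tag{5.3}$$

*For both $i'=1,2$, it satisfies $\|W_{i'}a\|_2\le L^C$ and*

$$P_{\tau'}W_{i'}a(y)\approx0\qquad\text{if }\tau'\in[s,2s]\text{ and } d_{i'}(y,z_j^{i'})>d_i(x,z_j^i)+9h. \tag{5.4}$$

We call $a$ a control for $(x,j,\tau)$.

*Proof.* Work first on $M_i$. Put $T=d(x,z_j)+3h$ and

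$$E=\{k:d(z_k,z_j)\le3h\}\times[-T,T]\times[\sigma,2\sigma],\qquad\mathcal N(f)=\sup_{(k,t,\zeta)\in E}|\mathcal C_tP_\zeta f(z_k)|.$$

Let $\|f\|_2=1$. By (4.1), $u=L^{-C}\mathcal C_tP_{2\sigma}f$ is a normalized wave for a suitable $C$. Let $z\in B(z_j,h)$ be the endpoint of the geodesic in the definition of goodness.

Suppose $\mathcal N(f)\le e^{-L}/4$. For each $|t|\le T$, apply Lemma 4.1 to the heat flow of $\mathcal C_tf$ and the set of sensors, with $\rho=L^{-4}$ and $k=\lceil L^2\rceil$. It gives $|u|\le e^{-L}$ on $[-T,T]\times B(z,h)$.

In Theorem C we now have $m\le(A_0+2)\log(1/h)$. Thus $e^{C_0m}/L\le h^{10}\le\tau-2\sigma$. Also $T-D-h\ge h$. Since $u_{\tau-2\sigma}(0,x)=L^{-C}P_\tau f(x)$, we conclude that

$$|P_\tau f(x)|\le L^Ce^{-h^2/16s}\approx0.$$

If instead $\mathcal N(f)>e^{-L}/4$, then $|P_\tau f(x)|\le L^C\le e^{2L}\mathcal N(f)$. So for every $f$,

$$|P_\tau f(x)|\le e^{2L}\mathcal N(f)+e^{-c/h}\|f\|_2.$$

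The Hahn–Banach theorem in $C(E)\oplus L^2(M_i)$ gives a measure $a$ on $E$, of total variation at most $e^{2L}$, satisfying (5.3). The norm bounds follow from (4.1) and (5.1).

By (5.2) and finite speed of propagation, the $L^2$ norm of $W_{i'}a$ outside $B(z_j^{i'},T+5h)$ is at most $e^{2L}L^Ce^{-h^2/8\sigma}$. This is negligible. The Gaussian upper bound at time $\tau'$ then gives (5.4). ∎

### The correspondence

For $x\in X_1$ and $y\in X_2$, write $x\sim y$ if

$$|d_1(x,z_j^1)-d_2(y,z_j^2)|\le9h\quad\text{for every }j\text{ good for both }x\text{ and }y.$$

Let $Y_x=\{y\in X_2:x\sim y\}$.

*Step 1: $Y_x$ has small diameter.* If $y,y'\in Y_x$, Lemma 5.2 shows that $|d_y-d_{y'}|\le20h$ on a set of measure at least $c$. By Lemma 4.2,

$$\operatorname{diam}Y_x\le\omega:=Ch^{1/(2n+3)}.$$

*Step 2: a point source at $x$ transfers to $Y_x$.* For each $x\in X_1$, fix a good index $j_x$ and a control $a_x$ for $(x,j_x,s)$. We claim that

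$$P_\tau W_2a_x(y)\approx0\qquad\text{for }y\in X_2\setminus Y_x,\ \tau\in[s,2s]. \tag{5.5}$$

Choose $j$, good for $x$ and $y$, that violates the defining inequality.

If $d_2(y,z_j^2)>d_1(x,z_j^1)+9h$, take a control $a$ for $(x,j,s)$. Then $\|W_1(a-a_x)\|_2\approx0$, so $\|W_2(a-a_x)\|_2\approx0$ by (5.1). Now (5.4) gives (5.5).

In the opposite case, take a control $a$ for $(y,j,\tau)$. By (5.1), (5.3) and (5.4),

$$P_\tau W_2a_x(y)\approx\langle W_2a_x,W_2a\rangle\approx\langle W_1a_x,W_1a\rangle\approx P_sW_1a(x)\approx0.$$

This proves (5.5).

Put $H_x=P_{2s}W_2a_x$. Apply Lemma 4.1 to the $h^2$-dense set $X_2$, with $\rho=h^2/\theta$ and $k=\lfloor\theta^2/h\rfloor$. Here $k\rho\le h$ and $k\rho^2\le s$. It follows that $H_x$ is negligible at every point of $M_2$ outside the closed $h$-neighborhood of $Y_x$. Everywhere, $|H_x|\le L^C$.

*Step 3: distances agree.* By (5.1) and (5.3), for $x,x'\in X_1$ and $0\le t\le\frac14$,

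$$\langle P_tH_x,H_{x'}\rangle\approx p_1(t+6s,x,x'). \tag{5.6}$$

Taking $t=0$ and $x=x'$ shows that $\|H_x\|_2\ge c$. Hence $Y_x$ is nonempty.

Now let $x\sim y$ and $x'\sim y'$, and take $t=\sqrt h$. Steps 1 and 2, (4.1) and (5.6) give

$$L^{-C}\exp\Big(-\frac{d_1(x,x')^2}{4t}\Big)\le L^C\exp\Big(-\frac{(d_2(y,y')-2\omega-2h)_+^2}{4t}\Big)+Ce^{-c/h}.$$

The left side is at least $e^{-C/\sqrt h}$, so the last term can be absorbed. Taking logarithms,

$$d_2(y,y')\le d_1(x,x')+2\omega+2h+C\sqrt{t\log L}\le d_1(x,x')+C\omega.$$

The same argument applies with $H_{x'}$ replaced by $p_2(\sigma,z_j^2,\cdot)$, which is produced by a point-mass control. It gives $d_2(y,z_j^2)\le d_1(x,z_j^1)+C\omega$ for every $j\in I$.

The definition of $\sim$ is symmetric in the two manifolds. So the reverse inequalities hold too, and every point of $X_2$ has a partner. Add the pairs $(z_j^1,z_j^2)$ to the relation and thicken it by $h^2$. By (5.2), the result is a correspondence of distortion at most $C\omega$. This proves Theorem A with

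$$\alpha=\frac{\beta}{5(2n+3)}.$$

For $\mathcal S$ we have $A_0=1$, so $\alpha$ depends only on $n$. ∎

*Proof of Corollary 1.* In both classes, the standard bounds $\lambda_l\ge cl^{2/n}$ and $\|\phi_l\|_\infty\le C(1+\lambda_l)^C$ hold [LY]. Summing $p=\sum e^{-\lambda_lt}\phi_l\otimes\phi_l$ gives hypothesis 2 with $C\delta$ in place of $\delta$.

For the last assertion we use [FIKLN, Proposition 1.7], a form of a theorem of Gromov. It states that two manifolds with $|\sec|\le\Lambda$ which are $(1+\kappa,\kappa r)$-quasi-isometric are $(1+C\kappa)$-bi-Lipschitz diffeomorphic, provided $\kappa$ is small and $r$ is less than $\sqrt{\kappa/\Lambda}$ and both injectivity radii. Take $r=|\log\delta|^{-\alpha/3}$ and $\kappa=Cr^2$. ∎

**Remark.** Theorem A also covers the $\delta$-close spectral data of [BKL]. Summing over their eigenvalue clusters shows that the heat kernels are $C\delta$-close in $L^2$ on the measurement ball for $t\in[\frac12,1]$. The uniform gradient bound then gives hypothesis 2 on a smaller ball, with a power of $\delta$. So one logarithm can be deleted from their main estimate.

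## 6. Proof of Theorem B

Use coordinates $x\in\mathbb R/\mathbb Z$ and $(\theta,y)\in(\mathbb R/2\pi\mathbb Z)^{n-1}$. Let $0\le\chi_1\le1$ be smooth and supported in $(0.25,0.3)$, with $\iota=\int\chi_1>0$. Let $\chi_2$ be its translate supported in $(0.6,0.65)$. For large odd $N$, define

$$g^\pm=a_\pm^2dx^2+d\theta^2+dy^2,\qquad a_\pm=1+N^{-k}(\chi_1(x)\pm\chi_2(x))\cos N\theta.$$

Put $U=\{|x|<0.05\}$ and use Riemannian volume. These metrics are bounded in $C^k$. Their curvatures are uniformly bounded, and their injectivity radii are uniformly bounded below.

**The heat kernels are close.** Write each integer as $l=jN+l'$ with $|l'|<N/2$. Let $\mathcal A$ be the Fourier multiplier $e^{il\theta}\mapsto(-1)^je^{il\theta}$. It commutes with derivatives and with functions of $x$, and it anticommutes with $e^{\pm iN\theta}$. Hence $\mathcal A\Delta_+=\Delta_-\mathcal A$ away from $\operatorname{supp}\chi_1$. Away from $\operatorname{supp}\chi_2$, we have $\Delta_+=\Delta_-$.

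Let $\zeta(x)$ be a cutoff equal to 1 on $[0.5,0.75]$ and supported in $[0.45,0.8]$. For $z\in U$, put $v=p^+(t,z,\cdot)$ and $\tilde v=v+\zeta(\mathcal Av-v)$. Then

$$(\partial_t-\Delta_-)\tilde v=-[\partial_x^2,\zeta](\mathcal Av-v). \tag{6.1}$$

The right side involves only Fourier coefficients $v_l$ with $|l|>N/2$. It is supported in the flat strips $0.3\le x\le0.6$ and $0.65\le x\le0.9$, at distance at least $0.1$ from their boundaries.

On these strips, $v_l$ is uniformly bounded for $t\le1$, vanishes at $t=0$, and solves

$$(\partial_t-\partial_x^2-\Delta_y+l^2)v_l=0.$$

Compare it with a multiple of $\cosh l(x-x_c)$, where $x_c$ is the center of the strip. With interior estimates, this gives $|v_l|+|\partial_xv_l|\le Ce^{-c|l|}$ on $\operatorname{supp}\zeta'$. Thus the right side of (6.1) is $O(e^{-cN})$.

Duhamel's formula gives $|\tilde v-p^-(t,z,\cdot)|\le Ce^{-cN}$ for $t\le1$. On $U$ we have $\tilde v=v$, which proves the first estimate.

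**The manifolds are not close.** For $g^+$, the $x$-circle at $\theta=\pi/N$ has length $1-2\iota N^{-k}$.

For $g^-$, choose a periodic function $G$ with $G'=\chi_1-\chi_2$ and $0\le G\le\iota$. The closed form $dx+N^{-k}d(G\cos N\theta)$ has squared norm at most

$$1+\iota^2N^{2-2k}\le1+\iota N^{-k}.$$

So every loop that winds in $x$ has $g^-$-length at least $1-\iota N^{-k}$. Every other noncontractible loop has length at least $2\pi$.

Suppose there is a correspondence of small distortion $\eta$. Divide the short $g^+$-circle into a fixed number $J$ of arcs, each much shorter than the injectivity radii. Join the points corresponding to their endpoints by minimizing $g^-$-geodesics. The resulting loop has length at most $1-2\iota N^{-k}+J\eta$.

This loop is not contractible. Otherwise we could transfer the vertices of a finely triangulated null-homotopy back to $g^+$ and fill in the small triangles, contracting the original circle. Hence $J\eta\ge\iota N^{-k}$, and $d_{GH}(g^+,g^-)\ge cN^{-k}$. ∎

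## References

[AKKLT] M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, *Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem*, Invent. Math. 158 (2004).

[BK] M. Belishev, Y. Kurylev, *To the reconstruction of a Riemannian manifold via its spectral data (BC-method)*, Comm. PDE 17 (1992).

[BKL] R. Bosi, Y. Kurylev, M. Lassas, *Reconstruction and stability in Gel'fand's inverse interior spectral problem*, Anal. PDE 15 (2022); arXiv:1702.07937.

[BILL] D. Burago, S. Ivanov, M. Lassas, J. Lu, *Quantitative stability of Gel'fand's inverse boundary problem*, Anal. PDE 18 (2025).

[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015); arXiv:1406.6534.

[FIKLN] C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas, H. Narayanan, *Reconstruction and interpolation of manifolds I: The geometric Whitney problem*, Found. Comput. Math. 20 (2020); arXiv:1508.00674.

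[FO] S. Filippas, L. Oksanen, *On the blowup of quantitative unique continuation estimates for waves and applications to stability estimates*, arXiv:2502.13040.

[HL] S. Honda, J. Lu, *Gel'fand's inverse problem under Ricci curvature bounds*, arXiv:2602.14527.

[KLLY] Y. Kurylev, M. Lassas, J. Lu, T. Yamaguchi, *Inverse spectral problems for collapsing manifolds I: Uniqueness and stability*, arXiv:1209.5875.

[LL] C. Laurent, M. Léautaud, *Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves*, J. Eur. Math. Soc. 21 (2019); arXiv:1506.04254.

[LLY] M. Lassas, J. Lu, T. Yamaguchi, *Inverse spectral problems for collapsing manifolds II: Quantitative stability of reconstruction for orbifolds*, arXiv:2404.16448.

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

[M] N. Mandache, *Exponential instability in an inverse problem for the Schrödinger equation*, Inverse Problems 17 (2001).

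[R] L. Robbiano, *Théorème d'unicité adapté au contrôle des solutions des problèmes hyperboliques*, Comm. PDE 16 (1991).

[T] D. Tataru, *Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem*, Comm. PDE 20 (1995).

Theorem and section numbers in [CN] and [FIKLN] refer to the arXiv versions.
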